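\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\title{Finiteness of Seminorms:\\ A Bernoulli Theorem for Chaos of Every Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
We characterize the expected supremum of a Rademacher chaos process of arbitrary order, up to constants depending only on the order. The characterization is given both as a pointwise domination by exponentials of polynomials and as a decomposition into an $\ell^1$-part and a chaining part. For order one it is a form of the Bernoulli theorem of Bednorz and Lata{\l}a. We derive it from a coupling theorem for bounded random vectors that pass a family of scalar polynomial tests. As a consequence we obtain a necessary and sufficient condition for a lower semicontinuous seminorm of a Rademacher chaos process to be finite.
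\end{abstract}

\section{Introduction}
Let $T$ be a countable set, $(Z_i)_{i\ge1}$ a Rademacher sequence and
\begin{equation}\label{chaos}
X_t=x(t)+\sum_{k=1}^d\ \sum_{i_1<\dots<i_k}x_{i_1,\dots,i_k}(t)Z_{i_1}\cdots Z_{i_k},\qquad t\in T,
\end{equation}
with convergence in $L^2$. Let $N\colon\R^T\to[0,\infty]$ be a lower semicontinuous pseudo-seminorm, such as the supremum or the $p$-variation. Basse \cite{B} proved that if $N(X)<\infty$ a.s., then all moments of $N(X)$ are finite and comparable with $E[N(X)]$. Two questions remain: for which coefficients is $N(X)$ finite, and how large is $E[N(X)]$?

For $d=1$ this was Talagrand's Bernoulli conjecture, proved in \cite{BL}. We answer both questions for every $d$; see Theorems~\ref{main} and~\ref{proc}.

\subsection{Chaos Processes and Condition $S_K$}
A point $x=(x^1,\dots,x^m)\in(\R^n)^m$ consists of $m$ \emph{blocks}. A \emph{polynomial} is a map into a Euclidean space which is affine in each block. A \emph{form} $a$ is linear in each block; we identify it with a tensor and write $a[x]$. For $J\subseteq[m]=\{1,\dots,m\}$, the tensor $D^JP(x)$ is the mixed derivative in the blocks $J$. All Euclidean norms are denoted by $|\cdot|$, and
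\[
|P|_x^2=\sum_{J\subseteq[m]}|D^JP(x)|^2 ,
\]
where $J=\emptyset$ contributes $|P(x)|^2$. Vectors and tensors are also regarded as polynomials in no blocks. A \emph{Rademacher array} has independent symmetric signs as coordinates. The constants $c,C>0$ depend only on the number of blocks and on the constant $K$ in the hypothesis at hand, never on any dimension.

\begin{definition}\label{def}
A random vector $\eta$ in $\R^n$ is \emph{$K$-subgaussian over} a random point $x$ \emph{given} $W$ if, for every non-random $\R^n$-valued polynomial $Q$,
\[
E\big[\exp\big(\ip{\eta}{Q(x)}-\tfrac{K^2}{2}|Q|_x^2\big)\,\big|\,W\big]\le1\quad\text{a.s.}
\]
We omit $x$ if it has no blocks, and $W$ if it is constant. A random point $Y$ satisfies \emph{Condition $S_K$} (given $W$) if each $Y^j$ is $K$-subgaussian over $(Y^1,\dots,Y^{j-1})$ (given $W$).
\end{definition}

By Fatou's lemma the null set may be chosen independently of $Q$, so $Q$ may depend on $W$. Multiplying blocks by positive constants only changes $K$. Independent centered coordinates in $[-K,K]$ satisfy $S_K$. It is essential that only polynomials are tested: if each block were subgaussian given the previous ones, the linear theory could simply be applied $d$ times.

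Let $\A$ be a finite symmetric set of real forms in $d$ blocks and $\e$ a Rademacher array. The quantity to be determined is
\[
\beta(\A)=E\big[\max_{a\in\A}a[\e]\big].
\]
We compare it with two functionals. A \emph{test} is a function
\[
\mathcal E(x)=\exp\big(\ip{x^j}{Q(x)}-\tfrac12|Q|_x^2\big),
\]
where $j\le d$ and $Q$ is a polynomial in the first $j-1$ blocks. The first functional is
\[
\gamma(\A)=\inf\Big\{\sum_k\pi_k:\ \max_{a\in\A}a[x]\le\sum_k\pi_k\mathcal E_k(x)\text{ for all }x\in[-1,1]^{nd}\Big\},
\]
where the infimum is over finite families of tests $\mathcal E_k$ and weights $\pi_k\ge0$.

For the second, let $I$ denote mutual information. For a random polynomial $P$ put
\[
R_x(P\mid W)=\inf_Q\big\{I(Q;P,x\mid W)+E|P-Q|_x^2\big\},
\]
the infimum being over all jointly distributed random polynomials $Q$. For any functional $F$ write $\widehat F(P)=\sum_{\lambda\in2^{\mathbb Z}}\lambda^{-1}F(\lambda P)$. Thus $\widehat R_x$ is the rate-distortion version of an entropy integral. With $\bar\e=(\e^1,\dots,\e^{d-1})$ let
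\[
\Delta(\A)=\sup_a\ \inf\big\{E|v|_1+\widehat R_{\bar\e}(P):\ a[\bar\e,\cdot\,]=v+P(\bar\e)\big\}.
\]
Here $a$ runs over the $\A$-valued random elements jointly distributed with $\bar\e$. The vector $v$ and the polynomial $P$ are functions of $(a,\bar\e)$.

\subsection{Results on Suprema of Chaos Processes}
Integrability of Banach space valued Rademacher chaos goes back to Borell \cite{Bo}. Two-sided moment estimates for real chaos are given in \cite{La,AL,Me}, and for vector-valued chaos by Zhao \cite{Zh}. In the vector-valued estimates the expected norm is one of the terms, and it is left undetermined.

For $d=1$ the expected supremum is described by Talagrand \cite{T87} in the Gaussian case and by Bednorz and Lata{\l}a \cite{BL} in the Rademacher case. Rate-distortion formulations and proofs are due to Liu \cite{Liu}, Zadik \cite{Za} and Liu and Zadik \cite{LZ}. Convex order and coupling versions are found in \cite{vH,HST,BM}. We use this linear theory as an input. For $d=2$ the chaining bound in the Hilbert--Schmidt and operator norms cannot be reversed, and the problem of finding a characterization is discussed, for Gaussian chaos, in \cite[Chapter~15]{T21}. We know of no published characterization for Rademacher chaos of any order $d\ge2$.

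The functional $\rho$ in Subsection~\ref{bias} is a real version of the analytic rank of Gowers and Wolf \cite{GW}. Its subadditivity follows an idea of Lovett \cite{Lo}. Proposition~\ref{inverse} is a weak real analogue of the comparison between analytic and partition rank, for which see \cite{CY}. The Gaussian perturbations in Lemma~\ref{wick} are in the spirit of the PAC-Bayesian method; compare \cite{AA}.

\section{Main results}
\begin{theorem}\label{main}
For every $d\ge1$ there is a constant $C$ such that, for all $n$ and $\A$,
\begin{itemize}
\item[(i)] $\beta(\A)\le\gamma(\A)\le C\beta(\A)$,
\item[(ii)] $C^{-1}\beta(\A)\le\Delta(\A)\le C\beta(\A)$.
\end{itemize}
\end{theorem}

By (i), every bound on a Rademacher chaos process can be certified using only $|\e_i^j|\le1$ and Hoeffding's inequality with polynomial coefficients. Part (ii) is the $\ell^1$ plus chaining decomposition, in which one chains through polynomials instead of points. Both come from the following coupling theorem.

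\begin{theorem}\label{coupling}
Let $Y=(Y^1,\dots,Y^d)$ satisfy $S_K$ and $|Y|_\infty\le K$. There are constants $c_1,\dots,c_d>0$, depending only on $d$ and $K$, and a Rademacher array $\e$ coupled with $Y$, such that $\xi=(\e^j-c_jY^j)_{j\le d}$ satisfies $S_C$ given $Y$. Consequently, for every form $a$ with values in a normed space and every continuous convex $\phi$,
\begin{equation}\label{cx}
E\big[a[\e]\,\big|\,Y\big]=c_1\cdots c_d\,a[Y]\qquad\text{and}\qquad E\phi(a[Y])\le E\phi(Ca[\e]).
\end{equation}
\end{theorem}

The proof of Theorem~\ref{coupling} uses three results. The first is the case $d=1$.

\begin{lemma}\label{linear}
If $u$ is $K$-subgaussian and $|u|_\infty\le K$, there is a Rademacher vector $\e$ such that $\e-cu$ is $\sqrt2$-subgaussian given $u$.
\end{lemma}
\begin{proof}
By \cite[Theorem~1.1]{BL}, every finite set $B$ lies in a sum $B_1+B_2$, where the $\ell^1$-radius of $B_1$ and the Gaussian width of $B_2$ are at most $CE\max_B\ip t\e$. Talagrand's subgaussian comparison theorem \cite[Theorem~2.10.11]{T21} then gives $E\max_B\ip tu\le CE\max_B\ip t\e$.

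We tensorize as in \cite{Liu,vH}. Let $\mathcal W(\theta,u)$ be the maximum of $E\ip\theta u$ over all couplings, with $\theta$ finitely valued. Apply the last inequality to $k$ independent copies of $u$, taking for $B$ the rearrangements of a $k$-tuple whose empirical law tends to that of $\theta$. Dividing by $k$ and letting $k\to\infty$ gives $\mathcal W(\theta,u)\le C\mathcal W(\theta,\e)$.

Let $g$ be a standard Gaussian vector conditioned on $[-1,1]^n$. Since $E[g\mid\operatorname{sign}g]$ is a fixed multiple of $\operatorname{sign}g$, we get $\mathcal W(\theta,2cu)\le\mathcal W(\theta,g)$. If $\phi$ is a finite maximum of affine functions, take for $\theta$ the slope of the one active at $2cu$. This gives $E\phi(2cu)\le E\phi(g)$, so $2cu$ is dominated by $g$ in convex order.

For finitely valued $u$, \cite[Proposition~3.3]{HST} now gives a coupling with $E[g\mid u]=cu$ in which the conditional law of $g$ has a log-concave density with respect to the law of $g$. Such a law is $1$-subgaussian about its mean. Round the coordinates of $g$ independently and without bias to signs. For general $u$, apply this to finitely valued conditional expectations of $u$ and take a weak limit.
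\end{proof}

\begin{lemma}\label{stable}
If $X$ satisfies $S_K$ and $\xi$ satisfies $S_K$ given $X$, then $X+\xi$ satisfies $S_C$.
\end{lemma}

The third result is the core of the paper. Let $\e$ be a Rademacher array with $m$ blocks, determined by a random element $\tau$. Let $\e'$ be a Rademacher array and $U$ uniform on $[-1,1]^{nm}$, with $\tau,\e',U$ independent. Put
\begin{equation}\label{base}
\sigma=\e+\e',\qquad z=(\sigma,U),\qquad x=\sigma+U,\qquad\omega=(\tau,z).
\end{equation}

\begin{proposition}\label{split}
Let $y$ be determined by $\tau$, $K$-subgaussian over $x$, and $|y|_\infty\le K$. Then $y=u+\eta$, with $u$ and $\eta$ determined by $\omega$, where $|u|_\infty\le C$, $u$ is $C$-subgaussian given $z$, and $\eta$ is $C$-subgaussian over $x$ given $\tau$.
\end{proposition}

Lemma~\ref{stable}, Proposition~\ref{split} and Theorem~\ref{main}(ii) are proved in Section~\ref{proofs}.

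\begin{proof}[Proof of Theorem~\ref{coupling}]
We use induction on $d$, starting from Lemma~\ref{linear}. Let $m=d-1$. Couple $\e=(\e^1,\dots,\e^m)$ with $(Y^1,\dots,Y^m)$ by the induction hypothesis, conditionally independently of $Y^d$. Take $\tau=(Y,\e)$ in \eqref{base}. Then $x^j=c_jY^j+\xi_1^j$ with $\xi_1=\xi+\e'+U$. By Lemma~\ref{stable}, $\xi_1$ satisfies $S_C$ given $Y$. Applying that lemma to $(c_1Y^1,\dots,c_mY^m,Y^d)$ and $(\xi_1,0)$ shows that $Y^d$ is $C$-subgaussian over $x$.

Write $Y^d=u+\eta$ as in Proposition~\ref{split}. Apply Lemma~\ref{linear} to the law of $u$ given $z$. We obtain a Rademacher vector $\e^d$, independent of $z$, such that $\e^d-cu$ is $\sqrt2$-subgaussian given $\omega$. Hence
\[
\xi^d=\e^d-cY^d=(\e^d-cu)-c\eta
\]
is $C$-subgaussian over $x$ given $\tau$, and therefore given $Y$. Given $Y$, the points $x$ and $\xi_1$ differ by a constant. So $(\xi_1,\xi^d)$ satisfies $S_C$ given $Y$.

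Finally, round the coordinates of $x/3$ independently and without bias to signs $\tilde\e$. The coordinates of $x$ are independent, symmetric and independent of $\e^d$, so $(\tilde\e,\e^d)$ is a Rademacher array. The rounding error satisfies $S_C$ given $(Y,\xi_1,\xi^d)$. Lemma~\ref{stable}, applied given $Y$, completes the induction.

To obtain \eqref{cx}, take $Q$ in Definition~\ref{def} to be $\theta$ times a monomial, use Jensen's inequality, and let $\theta\to0$ from both sides. This gives $E[\bigotimes_{j\in J}\xi^j\mid Y]=0$ for $J\ne\emptyset$, which is the identity in \eqref{cx}. The inequality follows by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
Every test satisfies $E\mathcal E(\e)\le1$, so $\beta\le\gamma$. Conversely, let $f(x)=\max_\A a[x]$ and $0<\gamma_0<\gamma(\A)$. No function $\gamma_0\sum\pi_k\mathcal E_k-f$ with $\sum\pi_k=1$ is strictly positive on the cube. By the Hahn--Banach theorem there is a probability $\nu$ on the cube with $\gamma_0L\le\int f\,d\nu$, where $L=\sup_{\mathcal E}\int\mathcal E\,d\nu\ge1$.

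Draw a point from $\nu$ with probability $1/L$, and take the origin otherwise. Multiply its blocks by independent signs and call the result $Y$. Then $Ef(Y)\ge\gamma_0$, and $E\mathcal E(Y)\le2$ for all tests. By \eqref{cx} it suffices to show that $Y$ satisfies $S_C$.

Fix $j$ and $Q$, and put $\chi=\ip{Y^j}{Q(Y)}$, $s=|Q|_Y$ and $\theta=|Q|_0$. We know that $(\chi,s)$ and $(-\chi,s)$ have the same law, and that $Ee^{\lambda\chi-\lambda^2s^2/2}\le2$ for all real $\lambda$. Hence
\[
P(|\chi|>t^2\theta)\le P(s>t\theta)+4e^{-t^2/2}.
\]
By induction on $j$, this gives $\|P(Y)\|_r\le C_r|P|_0$ for all $r<\infty$ and all polynomials $P$ in the first $j$ blocks: the induction hypothesis bounds the moments of $s$, and Minkowski's inequality passes from real to vector-valued $P$. By the Cauchy--Schwarz inequality,
\[
E(\cosh\chi-1)e^{-s^2}\le\min\{2,\sqrt2\|\chi\|_4^2\}\le C\min\{1,\theta^2\}.
\]
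On the other hand, $D^JQ(0)$ is the average of $D^JQ$ over the $2^d$ sign changes of $Y$. So $P(s\ge\theta)\ge2^{-d}$, and $E(1-e^{-s^2})\ge c\min\{1,\theta^2\}$. Since $\cosh(\chi/K)-1\le K^{-2}(\cosh\chi-1)$ for $K\ge1$, we get $Ee^{\chi/K-s^2}\le1$ for a large $K$ depending only on $d$. This is $S_{\sqrt2K}$.
\end{proof}

We now return to the process \eqref{chaos}. By \cite[Lemma~2.5]{B}, $N=\sup_l|x_l^*|$ for continuous linear functionals $x_l^*$ on $\R^T$. Extend the coefficients symmetrically, with zeros on the diagonals. Let $\A_{k,n}$ consist of the forms in $k$ blocks with coefficients $(\pm x_l^*(x_{i_1,\dots,i_k}))_{i_1,\dots,i_k\le n}$, for $l\le n$.

\begin{theorem}\label{proc}
Put $\Gamma=N(x)+\sum_{k=1}^d\sup_n\gamma(\A_{k,n})$. Then $N(X)<\infty$ a.s.\ if and only if $\Gamma<\infty$, and $C^{-1}\Gamma\le E[N(X)]\le C\Gamma$. The same holds with $\Delta$ in place of $\gamma$.
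\end{theorem}
\begin{proof}
By \cite[Theorem~2.7]{B}, $N(X)$ is finite a.s.\ if and only if it is integrable. By martingale convergence,
\[
E[N(X)]=\sup_nE\max_{l\le n}\big|E[x_l^*(X)\mid Z_1,\dots,Z_n]\big|.
\]
The expected norm of a tetrahedral polynomial is comparable with the sum of the expected norms of its decoupled homogeneous parts; see \cite[Theorem~1.1 and Proposition~1.2]{AL}. Now apply Theorem~\ref{main}.
\end{proof}

The Gaussian comparison is a limiting case. If $Y$ is bounded and satisfies $S_K$, replace each coordinate $Y_i^j$ by $L$ copies of $Y_i^j/\sqrt L$. This preserves $S_K$, and for large $L$ the new coordinates are bounded by $K$. Then \eqref{cx} and the central limit theorem give $E\|a[Y]\|\le CE\|a[G]\|$ for a standard Gaussian point $G$.

\section{Proofs of Lemma~\ref{stable}, Proposition~\ref{split} and Theorem~\ref{main}(ii)}\label{proofs}
Proposition~\ref{split} is proved by duality. The dual statement concerns a random vector which has low complexity given $z$, and which given $\tau$ is a polynomial in $x$ of low complexity. We show that, up to an error in $\ell^1$, it is a polynomial of low complexity without any conditioning. This polynomial is extracted one coefficient at a time.

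\subsection{Information Estimates}
All spaces are standard Borel and are enlarged when necessary, and all choices are made measurably. A variable drawn from a conditional law is conditionally independent of everything else. The letter $Z$ now denotes a fresh standard Gaussian vector, and sums over $\lambda$ or $\Lambda$ run over $2^{\mathbb Z}$.

We write $\KL(V\mid W\,\|\,\mu)$ for the expected relative entropy of the law of $V$ given $W$ with respect to $\mu$, which may depend on $W$. If $\mu$ is omitted it is the standard Gaussian law. We freely use the chain rule, data processing, the entropy inequality $\int F\,d\nu\le\KL(\nu\|\mu)+\log\int e^Fd\mu$, and
\[
I(V;V'\mid W)\le\KL(V\mid V',W\,\|\,\mu)\qquad\text{if $\mu$ depends only on $W$.}
\]

For a vector $v$ put $H(v\mid W)=I(v;v+Z\mid W)$. Let $m(\lambda)$ be the least mean square error in estimating $v$ from $(\lambda v+Z,W)$. It is nonincreasing, and $H(\lambda v\mid W)=\int_0^\lambda s\,m(s)\,ds$ by \cite{GSV}. Therefore
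\begin{equation}\label{mmse}
E\big|v-E[v\mid v+Z,W]\big|^2\le2H(v\mid W),\qquad H\le R\le3H .
\end{equation}

If $\omega$ is any random element that determines $P$, $x$ and $W$, put
\[
\Phi_x(P\mid W)=\inf\big\{\lambda^{-1}I(Q;\omega\mid W)+\lambda E|Q|_x^2:\ \lambda>0,\ E[Q\mid\omega]=P\big\}.
\]
The value does not depend on the choice of $\omega$. It is a seminorm in $P$: given $(Q_i,\lambda_i)$, let $1/\lambda=\sum1/\lambda_i$ and take $Q=\lambda_iQ_i/\lambda$ with probability $\lambda/\lambda_i$. Both $R_x$ and $\Phi_x$ decrease when $W$ is enlarged. For vectors, $Q=v+\|v\|_2Z$ shows that $\Phi$ is continuous on $L^2$.

\begin{lemma}\label{dual}
Let $\eta\in L^2$ be determined by $\omega$, and let $x$ have all moments. If $\eta$ is $K$-subgaussian over $x$ given $W$, then $E\ip\eta{P(x)}\le K\Phi_x(P\mid W)$ for all $P$ determined by $\omega$. Conversely, this inequality implies that $\eta$ is $\sqrt2K$-subgaussian over $x$ given $W$.
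\end{lemma}
\begin{proof}
The first claim is the entropy inequality for the law of $\omega$ given $(Q,W)$.

For the converse fix $Q_0$ and put $F=\ip\eta{Q_0(x)}-K^2|Q_0|_x^2$. Let $B=\{E[e^{F\wedge k}\mid W]>1\}$ and $f=1_Be^{F\wedge k}/E[e^{F\wedge k}\mid W]$. Given $\omega$, let $Q=Q_0$ with probability $\theta f$ and $Q=0$ otherwise. Then $I(Q;\omega\mid W)\le\theta Ef\log f+O(\theta^2)$. Taking $\lambda=K$ and $\theta\to0$ gives $EfF\le Ef\log f$, which forces $P(B)=0$. Let $k\to\infty$.
\end{proof}

An \emph{erasure kernel} reveals each coordinate of a Rademacher array independently, with probability at most $3/4$, and may append independent noise. The next lemma is an entropy form of hypercontractivity, in the manner of \cite{AG}.

\begin{lemma}\label{erasure}
Let $S$ determine a Rademacher array and let $\mu$ be an erasure kernel for it. For arbitrary jointly distributed $y$ and $V$,
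\[
I(V;S,y)\le7\,I(V;S\mid y)+14\,\KL(y\mid S,V\,\|\,\mu).
\]
\end{lemma}
\begin{proof}
If $y$ is drawn from $\mu$, Bonami's inequality \cite{Bon} gives $\|E[f(S)\mid y]\|_2\le\|f\|_{7/4}$, and so $Ef(S)g(y)\le\|f\|_{7/4}\|g\|_2$. By the entropy inequality, any law $\nu$ of $(S,y)$ satisfies $\frac47\KL(\nu_S)+\frac12\KL(\nu_y)\le\KL(\nu)$, relative to this reference law and its marginals. Apply this to the actual law of $(S,y)$ given $V$:
\[
I(V;y)\le\tfrac67I(V;S)+2\KL(y\mid S,V\,\|\,\mu).
\]
Add $I(V;S\mid y)$ and rearrange. The terms are finite if $V$ is finitely valued, and the general case follows by quantizing $V$.
\end{proof}

\begin{lemma}\label{entropy}
(i) For vectors, $\widehat R(v\mid W)\le C\Phi(v\mid W)$.

(ii) Suppose that, given $W$, the coordinates of $x-x_0$ are independent, symmetric and bounded by $2$, where $x_0$ is determined by $W$. Then $\widehat R_x(P\mid W)\le C\Phi_x(P\mid W)$.
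\end{lemma}
\begin{proof}
We work conditionally on $W$ and drop it from the notation.

(i) This is the majorizing measure theorem in the form of \cite{Liu}; we follow the method of \cite{Za}. The entropy inequality gives $\mathcal W(v,Z)\le\Phi(v)$. For finitely valued $v$ and real numbers $c_t$, indexed by the values of $v$, put
\[
F(\lambda)=E\max_t\big(\ip tZ-c_t-\tfrac\lambda2|t-v|^2\big)+Ec_v\ \ge0 .
\]
The maximizer is a function of $\lambda v+Z$, so $-F'(\lambda)\ge m(\lambda)/2$ a.e. By Kantorovich duality, $\inf_cF(0)=\mathcal W(v,Z)$. Thus
\[
\int_0^\infty H(\lambda v)\lambda^{-2}\,d\lambda=\int_0^\infty m(\lambda)\,d\lambda\le2\mathcal W(v,Z).
\]
This extends to $v\in L^2$ by lower semicontinuity of $H$. Now use \eqref{mmse}.

(ii) Let $\omega=(P,x)$. Round $(x-x_0)/2$ without bias to a Rademacher array $\e^*$. Independently for each coordinate, let $y-x_0$ equal $4\e^*$ or $0$ with equal probabilities. Given $\omega$, the coordinates of $y-x$ are independent and centered, with variance at most $8$. Hence for $Q$ drawn from $\omega$,
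\begin{equation}\label{jets}
E|D^JQ(y)-D^JQ(x)|^2\le C\sum_{J'\supsetneq J}E|D^{J'}Q(x)|^2 .
\end{equation}
If $E[Q\mid\omega]=P$, then $E[D^JQ(y)\mid\omega,y]=D^JP(y)$. So (i) gives $\widehat R(D^JP(y)\mid y)\le C\Phi_x(P)$. It remains to prove, for every $P$, that
\[
R_x(P)\le Cp,\qquad p=\sum_JR(D^JP(y)\mid y).
\]

Treat the sets $J$ in order of decreasing size, starting with $Q=0$. Suppose that $Q$ is drawn from $\omega$, that $I(Q;\omega)\le Cp$, and that $E|D^{J'}(P-Q)(x)|^2\le Cp$ for the sets already treated. Put $a=D^J(P-Q)(x)$ and $V=(Q,a+Z)$. By \eqref{jets} for $P-Q$, and \eqref{mmse},
\[
I(V;\omega\mid y)\le I(Q;\omega)+R(a\mid Q,y)\le Cp .
\]
Lemma~\ref{erasure} with $S=(\omega,\e^*)$ gives $I(V;\omega)\le Cp$. By \eqref{mmse}, $\hat a=E[a\mid V]$ satisfies $E|a-\hat a|^2\le Cp$. Add to $Q$ the form $\hat a$ in the blocks $J$. This treats $J$ and leaves the earlier derivatives unchanged.
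\end{proof}

\subsection{Proof of Lemma~\ref{stable}}
Given tensors $v_J\in(\R^n)^{\otimes J}$ for $J\neq\emptyset$, define commuting operators $\partial_JP=D^JP[v_J]$. Note that $\partial_J\partial_{J'}=0$ if $J\cap J'\ne\emptyset$. For a form $b$ in $m$ blocks put $b_v=\exp(-\sum_J\partial_J)b$. This is a polynomial with leading coefficient $b$.

For each $j$ we have $b_v=(1-\sum_{J\ni j}\partial_J)P_j$, where $P_j$ is linear in $x^j$. Hence, for real $b$,
\begin{equation}\label{appell}
b_v(x)=\ip{x^j}{D^{\{j\}}b_v(x)}-\sum_{J\ni j}\partial_Jb_v(x).
\end{equation}

\begin{lemma}\label{wick}
Let $X$ satisfy $S_K$ and be determined by $\omega$. Let $b$ be a random form and $p=I(b;\omega)+E|b|^2$. There is a random $v=(v_J)$ with $\KL(v\mid b,\omega)+E|b_v|_X^2\le Cp$. In particular $I(b,v;\omega)\le Cp$.
\end{lemma}
\begin{proof}
The case of no blocks is trivial. Write $X=(X',X^m)$ and regard $b$ as an operator-valued form in $m-1$ blocks. Induction gives $v'$ and an operator-valued polynomial $B=b_{v'}$ with $E|B|_{X'}^2\le Cp$.

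Let $\mathcal B=(D^JB)_{J\subseteq[m-1]}$, regarded as an operator on $\R^n$. For $w=(w_J)_{J\subseteq[m-1]}$, with $w_J\in(\R^n)^{\otimes(J\cup\{m\})}$, put $Lw=\sum_JD^J\mathcal B(X')[w_J]$. Then $E|L|^2\le Cp$. If $v_{J\cup\{m\}}=w_J$, then
\[
|b_v|_X^2=|B|_{X'}^2+|\mathcal B(X')X^m-Lw|^2 .
\]
Put $\zeta=(1+LL^\top)^{-1}\mathcal B(X')X^m$ and $w=L^\top\zeta+Z$. Then $\mathcal B(X')X^m-Lw=\zeta-LZ$, and $w$ costs relative entropy $\frac12E|L^\top\zeta|^2$. So it suffices to bound
\[
r=E\big(|\zeta|^2+|L^\top\zeta|^2\big)=E\ip{\zeta}{\mathcal B(X')X^m}.
\]
This is finite, being at most $E|X^m|^2$.

With a fresh $Z$, let $Q=\mathcal B^\top(\zeta+4KZ)$. Then $E\ip{X^m}{Q(X')}=r$, and
\[
I(Q;\omega)\le Cp+\frac r{32K^2},\qquad E|Q|_{X'}^2=E|L^\top(\zeta+4KZ)|^2\le r+Cp .
\]
Lemma~\ref{dual} with $\lambda=1/(4K)$ gives $r\le Cp+3r/8$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{stable}]
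We first show that if $X$ satisfies $S_K$, then for every $j$ and every random polynomial $Q$ in the blocks other than $j$,
\begin{equation}\label{perm}
E\ip{X^j}{Q(X)}\le Cp,\qquad p=I(Q;X)+E|Q|_X^2 .
\end{equation}
Remove the coefficients of $Q$ in order of decreasing degree. Let $J$ be the next set, and regard its coefficient $b=D^JQ$ as a real form in the blocks $J\cup\{j\}$. Take $v$ from Lemma~\ref{wick}. The polynomial $Q-D^{\{j\}}b_v$ has lost this coefficient, and its value of $p$ has grown by at most a constant factor.

Let $k=\max(J\cup\{j\})$. By \eqref{appell} for $j$ and for $k$, the term $\ip{X^j}{D^{\{j\}}b_v(X)}$ equals $\ip{X^k}{D^{\{k\}}b_v(X)}$ plus a signed sum of terms $\ip{v_{J'}}{D^{J'}b_v(X)}$. The first has expectation at most $Cp$ by $S_K$ and Lemma~\ref{dual}. The tensor $D^{J'}b_v$ does not involve $v_{J'}$. So the entropy inequality bounds the expectation of each remaining term by $\KL(v\mid b,X)+\frac12E|b_v|_X^2\le Cp$. This proves \eqref{perm}.

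In the setting of the lemma, the point $(X,\xi)$ with twice as many blocks satisfies $S_K$. If $Q$ depends on the blocks before $j$, then $\tilde Q(x,\xi)=Q(x+\xi)$ is a polynomial with $|\tilde Q|_{(X,\xi)}\le C|Q|_{X+\xi}$. Apply \eqref{perm} to the blocks $X^j$ and $\xi^j$ and to all multiples of $\tilde Q$. Add the two bounds and use Lemma~\ref{dual}.
\end{proof}

\subsection{Forms which are Often Small}\label{bias}
For a form $a$ and a standard Gaussian point $G$ put
\begin{equation}\label{rho}
\rho(a)=-\log Ee^{-|a[G]|^2/2}=\min_\delta\big\{\KL(\delta)+\tfrac12E|a[\delta]|^2\big\}.
\end{equation}
The minimum is attained when $\delta$ has the \emph{Gibbs law}, with Gaussian density proportional to $e^{-|a[\delta]|^2/2}$. We have $\rho(a)\le|a|^2/2$, and $\rho(a)\le\rho(\lambda a)\le\lambda^2\rho(a)$ for $\lambda\ge1$. For a matrix, $\rho(B)=\frac12\log\det(1+B^\top B)$.

For $J\ne\emptyset$, the \emph{$J$-flattening} of $a$ is the matrix with columns indexed by the blocks $J$, and rows indexed by the other blocks and the output. Let $\|a\|_{J,r}$ be its Schatten $r$-norm. Minimizing over all decompositions $a=\sum_Ja_J$, put
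\[
\|a\|_*=\min\sum_J\|a_J\|_{J,1},\qquad\{a\}=\min\sum_J\|a_J\|_{J,1/2}^{1/2}.
\]
Both are subadditive.

\begin{lemma}\label{props}
(i) For forms $a_1,\dots,a_k$ in arbitrary sets of blocks, there is a random point $\delta$ with $\KL(\delta)+\frac12\sum E|a_i[\delta]|^2\le\sum\rho(a_i)$. In particular $\rho(a+b)\le2\rho(a)+2\rho(b)$.

(ii) $\rho(a)\le C\{a\}$ and $\widehat\rho(a)\le C\|a\|_*$.

(iii) Let $\mu$ be a product law in which each block is either standard Gaussian or a translate of $U_1-U_0$, where $U_0,U_1$ are independent and uniform on $[-1,1]^n$. Then $\rho(a)\le C(\KL(\delta\,\|\,\mu)+E|a[\delta]|^2)$ for every random point $\delta$.
\end{lemma}
\begin{proof}
(i) Consider functions which, in each block separately, are positive mixtures of functions $e^{-\ip{x^j}{Ax^j}}$ with $A\ge0$. This class is closed under products and under integrating out a block. Since $\det(1+A+A')\le\det(1+A)\det(1+A')$, two such functions are positively correlated in each Gaussian block, and hence in $G$. Use the Gibbs law of $\prod e^{-|a_i[\delta]|^2/2}$.

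(ii) Let $\sum s_iu_i\otimes v_i$ be the singular value decomposition of the $J$-flattening. Jensen's inequality in the blocks outside $J$, followed by (i), gives $\rho(a)\le\sum\rho(s_iu_i)$. Integrating out one block of $u_i$ and using Jensen's inequality again gives $\rho(s_iu_i)\le\frac12\log(1+s_i^2)$. Both bounds follow.

(iii) Let $B$ be a matrix, and let $\delta$ be a translate of $U_1-U_0$. Let $s_i$ be independent exponential variables with mean $10/3$. Since $(\sin t/t)^2\le(1+t^2/3)^{-1}$, the Fourier transform gives
\[
Ee^{-5|B\delta|^2/2}\le E\det(1+B\operatorname{diag}(s)B^\top)^{-1/2}.
\]
By the Cauchy--Binet formula, the logarithm of this determinant is convex in $(\log s_i)$. So it is at least $2\rho(B)+\sum\pi_i\log s_i$, with constants $\pi_i\in[0,1]$. As $Es_i^{-1/2}=\sqrt{3\pi/10}<1$, the right side is at most $e^{-\rho(B)}$.

By the entropy inequality, $\rho(B)\le\KL(\delta\,\|\,\mu)+\frac52E|B\delta|^2$ for arbitrary $\delta$. Now replace the non-Gaussian blocks one at a time, conditionally on the others, by their Gibbs laws. Each replacement multiplies the functional in \eqref{rho} by at most $5$.
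\end{proof}

We need a converse of (ii).

\begin{proposition}\label{inverse}
For each $m$ there is $\kappa\in(0,1/4]$ with the following property. Let $a$ be a form in $m$ blocks and $q(\Lambda)=\sum_{\lambda\le\Lambda}(\Lambda/\lambda)^{1-\kappa}\rho(\lambda a)$. For each dyadic $\Lambda$ there is a finite decomposition $a=h+\sum_{\lambda\le\Lambda}\sum_Ja_{\lambda,J}$ with
\[
|\Lambda h|^2\le Cq(\Lambda),\qquad\|\lambda a_{\lambda,J}\|_{J,r}^r\le Cq(\lambda)\quad\text{for }\tfrac12\le r\le1+\kappa .
\]
Consequently, for $m\ge1$, $\{\Lambda(a-h)\}\le Cq(\Lambda)$ and $\|a\|_*\le C\widehat\rho(a)$.
\end{proposition}
\begin{proof}
The consequences follow by summing over $\lambda$, and for the second by letting $\Lambda\to\infty$. For $m=0$ take $h=a$. Let $m\ge1$, and let $\kappa'$ be the exponent for $m-1$. Let $M$ be a large power of $2$, with $r:=1+1/\log M\le1+\kappa'$. In this proof $C$ does not depend on $M$ until $M$ has been fixed.

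\emph{Claim.} Suppose that $|f|^2\le p$ and $\rho(\lambda f)\le p\sqrt\lambda$ for dyadic $1\le\lambda\le M$. Then there are a dyadic $L\in[M^{7/8},M]$ and a decomposition $f=h+\sum f_J$ with
\begin{equation}\label{gain}
|Lh|^2+\sum_J\|Lf_J\|_{J,1/2}^{1/2}\le\frac{CLp}{\sqrt{\log M}},\qquad\sum_J\|f_J\|_{J,r}^r\le C_Mp .
\end{equation}

To prove this, fix $\lambda$ and let $(\delta',\delta^m)$ have the Gibbs law of $\lambda f$. Put $B=\lambda f[\delta',\cdot\,]$. By \eqref{rho}, both $E\rho(B)$ and $E\rho(\lambda f[\,\cdot\,,\delta^m])$ are at most $p\sqrt\lambda$. Fix a value of $\delta'$ for which the sum of the conditional expectations is at most $2p\sqrt\lambda$. Then $\delta^m$ is centered Gaussian with covariance $(1+B^\top B)^{-1}$. The spectral subspace $E_\lambda$ on which $B^\top B\le1$ has codimension at most $6p\sqrt\lambda$.

Let $\Pi$ be the projection onto $\bigcap_\lambda E_\lambda$, let $g$ be standard Gaussian, and put $f_g=f[\,\cdot\,,\Pi g]$. Each of the above covariances dominates $\Pi/2$, so $\sqrt2\,\Pi g$ is a sum of two copies of $\delta^m$. Hence $E\rho(\lambda f_g)\le8p\sqrt\lambda$, and
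\[
p_g=|f_g|^2+\sum_{1\le\lambda\le M}\lambda^{\kappa'-1}\rho(\lambda f_g)\qquad\text{satisfies}\qquad Ep_g\le Cp .
\]
The function $q$ of $f_g$ is at most $Cp_g\min\{\lambda^2,\lambda^{1-\kappa'}\}$ for $\lambda\le M$. Apply the induction hypothesis with $\Lambda=M$ and sum over $\lambda$. This gives $f_g=h(g)+\sum_J\ell_J(g)$, where $J\subseteq[m-1]$, with
\[
|h(g)|^2\le Cp_gM^{-1-\kappa'},\qquad\|\ell_J(g)\|_{J,r}^r\le Cp_g .
\]

We have $f\Pi=E[f_g\otimes g]$, and $h_0=E[h(g)\otimes g]$ satisfies $|h_0|^2\le CpM^{-1-\kappa'}$ by Bessel's inequality. The noncommutative Khintchine inequality \cite[Section~9.8]{Pi} states that, for $s\ge2$ and any form $k$,
\[
\big(E\|k[\,\cdot\,,g]\|_{J,s}^s\big)^{1/s}\le C\sqrt s\,\max\{\|k\|_{J,s},\|k\|_{J\cup\{m\},s}\}.
\]
Use its dual, with $s=1+\log M$ conjugate to $r$, on each $E[\ell_J(g)\otimes g]$. We obtain
\[
f\Pi=h_0+\sum_J\tilde f_J,\qquad\sum_J\|\tilde f_J\|_{J,r}^r\le Cp\sqrt{\log M}.
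\]

Let $s_i$ run through the singular values of all these flattenings, and put $\psi(t)=\min\{t^2,\sqrt t\}$. Then $\sum_LL^{-r}\sum_i\psi(Ls_i)\le C\sum_is_i^r$. There are at least $c\log M$ dyadic $L$ in $[M^{7/8},M]$, and $L^r\le eL$ for each of them. So one of them satisfies
\[
\sum_i\psi(Ls_i)\le CLp/\sqrt{\log M}.
\]
Move the singular values below $1/L$ into $h$, together with $h_0$.

The remaining part $f(1-\Pi)$ has norm at most $\sqrt p$, and its $\{m\}$-flattening has rank at most $Cp\sqrt M$. By H\"older's inequality, it contributes at most $CL^{1/2}M^{3/8}p\le CLpM^{-1/16}$ to the first sum in \eqref{gain}, and at most $C_Mp$ to the second. The claim follows.

\emph{Iteration.} Choose $\kappa>0$ with $M^\kappa\le2$ and $\kappa\le\kappa'$. We construct $\lambda_k$ and $h_k$ with
\begin{equation}\label{state}
|\lambda_kh_k|^2+\{\lambda_k(a-h_k)\}\le M^2q(\lambda_k).
\end{equation}
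Since $\rho(\lambda a)\sim\lambda^2|a|^2/2$ as $\lambda\to0$, we may start with $h_0=a$ and a small $\lambda_0\le\Lambda$. By Lemma~\ref{props}, \eqref{state} implies that $f=\lambda_kh_k$ satisfies the hypothesis of the claim with $p=CM^2q(\lambda_k)$. Put $\lambda_{k+1}=L\lambda_k$, $h_{k+1}=h/\lambda_k$ and $a_{\lambda_{k+1},J}=f_J/\lambda_k$. The left side of \eqref{state} at step $k+1$ is at most
\[
\big(CL/\sqrt{\log M}+\sqrt L\big)M^2q(\lambda_k)\le\tfrac12LM^2q(\lambda_k)\le M^2q(\lambda_{k+1}),
\]
once $M$ is fixed large enough. Stop at the last $k$ with $\lambda_k\le\Lambda$. The bounds on $a_{\lambda,J}$ follow from \eqref{gain}, because $1+\kappa\le r$.
\end{proof}

For a random form put $R^\rho(a\mid W)=\inf_b\{I(b;a\mid W)+E\rho(a-b)\}$. It is at most $R(a\mid W)$ and at most $E\rho(a)$. It satisfies $R^\rho(a+a')\le2R^\rho(a)+2R^\rho(a')$, also conditionally.

\begin{lemma}\label{decomp}
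Let $a\in L^2$ be a random form in $m\ge1$ blocks with $\widehat{R^\rho}(a)\le1$. Then $a=h+\ell$, with $h$ and $\ell$ determined by $a$, and $\Phi(h)+E\|\ell\|_*\le C$.
\end{lemma}
\begin{proof}
By Lemma~\ref{entropy}(i) and the continuity of $\Phi$, we may put a small error into $h$ and assume that $a$ is finitely valued. Draw $b_\lambda$ from $a$, independently for each $\lambda$, so that
\[
p_\lambda=I(b_\lambda;a)+E\rho(\lambda(a-b_\lambda))\qquad\text{satisfies}\qquad\sum_\lambda p_\lambda/\lambda\le C .
\]
We may take $b_\lambda=0$ for $\lambda\le\Lambda_0$, and $b_\lambda=a$ for large $\lambda$. The numbers $\tilde p_\Lambda=\sum_{\lambda\le\Lambda}(\Lambda/\lambda)^{1-\kappa}p_\lambda$ also satisfy $\sum\tilde p_\Lambda/\Lambda\le C$.

For $\Lambda>\Lambda_0$ draw $a_\Lambda$ from the law of $a$ given $(b_\lambda)_{\lambda\le\Lambda}$, and otherwise put $a_\Lambda=0$. Let $d_\Lambda=a_{2\Lambda}-a_\Lambda$. Only finitely many $d_\Lambda$ are non-zero, and their sum is $a$. Comparing with $b_\lambda$ gives
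\[
E\rho(\lambda d_\Lambda)\le4p_\lambda\quad(\lambda\le\Lambda),\qquad E\rho(\lambda(a-a_\lambda))\le4p_\lambda .
\]
Also $I(d_\Lambda;a)\le\tilde p_{2\Lambda}$. Proposition~\ref{inverse} gives $d_\Lambda=h_\Lambda+\ell_\Lambda$ with $E|\Lambda h_\Lambda|^2+E\{\Lambda\ell_\Lambda\}\le C\tilde p_\Lambda$. Therefore $h=\sum_\Lambda E[h_\Lambda\mid a]$ satisfies $\Phi(h)\le C$.

For every $\lambda$, the form $\ell'=\sum_\Lambda\ell_\Lambda$ equals $(a-a_\lambda)+\sum_{\Lambda<\lambda}\ell_\Lambda-\sum_{\Lambda\ge\lambda}h_\Lambda$. By Lemma~\ref{props} and the Cauchy--Schwarz inequality,
\[
E\rho(\lambda\ell')\le C\Big(p_\lambda+\sum_{\Lambda<\lambda}(\lambda/\Lambda)^{1/2}\tilde p_\Lambda+\sum_{\Lambda\ge\lambda}(\lambda/\Lambda)^{3/2}\tilde p_\Lambda\Big).
\]
Hence $E\|\ell'\|_*\le CE\widehat\rho(\ell')\le C$. Take $\ell=E[\ell'\mid a]$.
\end{proof}

\begin{lemma}\label{replica}
Let $\mu$ be as in Lemma~\ref{props}(iii), with translations determined by $W$. For arbitrary jointly distributed $a,\delta,w,W$,
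\[
R^\rho(a\mid W)\le C\big(\KL(\delta\mid a,W\,\|\,\mu)+I(\delta,w;a\mid W)+E|a[\delta]-w|^2\big).
\]
\end{lemma}
\begin{proof}
Draw $b$ from the law of $a$ given $(\delta,w,W)$. Both $I(b;a\mid W)$ and $I(\delta;b\mid a,W)$ are at most $I(\delta,w;a\mid W)$. The second bound controls $\KL(\delta\mid a,b,W\,\|\,\mu)$. Moreover $E|(a-b)[\delta]|^2\le4E|a[\delta]-w|^2$. Apply Lemma~\ref{props}(iii) to $a-b$, conditionally on $(a,b,W)$.
\end{proof}

\subsection{Proofs of Proposition~\ref{split} and Theorem~\ref{main}(ii)}
We use the notation \eqref{base}. An $n\times n$ matrix is regarded as a form in an additional block, numbered $0$. If $P$ is a matrix-valued polynomial, then $D^JP(x)$ is a form in the blocks $J_0=J\cup\{0\}$.

\begin{lemma}\label{global}
Let $P\in L^2$ be a matrix-valued polynomial determined by $\omega$, and let $J\subseteq[m]$. Then
\[
R^\rho(D^JP(x))\le C\Big(R_x(P\mid\tau)+R^\rho(P(x)\mid z)+\sum_{j\in[m]\setminus J}E\rho\big(D^{J\cup\{j\}}P(x)\big)\Big).
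\]
\end{lemma}
\begin{proof}
Let $p$ exceed the expression in parentheses. Draw a polynomial $A$ and a matrix $w$ from $\omega$, nearly attaining the first two terms. Put $S=(\tau,A)$, and let $\nu$ be the law of $z$ given $\tau$. Then
\[
\KL(z\mid S\,\|\,\nu)+I(w;S\mid z)+E\rho(A(x)-w)+\sum_{j\notin J}E\rho\big(D^{J\cup\{j\}}A(x)\big)\le Cp ,
\]
and it suffices to bound $R^\rho(D^JA(x))$.

\emph{Step 1: a conditional bound.} Successively for $j\in J$, replace $z^j$ by two copies $z_i^j=(\sigma_i^j,U_i^j)$, $i=0,1$, conditionally independent given $S$ and all other current blocks. This produces a cube $(z_\iota)_{\iota\in\{0,1\}^J}$, in which each $(S,z_\iota)$ has the law of $(S,z)$. As reference law take all copies independent given $\tau$. Each doubling at most doubles the relative entropy given $S$, so that of the cube is at most $Cp$.

Let $y^j=(\sigma_0^j,\sigma_1^j)$ for $j\in J$ and $y^j=z^j$ otherwise, and let $\mathbf U=(U_i^j)_{j\in J,\,i=0,1}$. Under the reference law, $y$ is drawn from an erasure kernel $\mu$ for $\e$, and $\mathbf U$ is uniform and independent of $(S,y)$.

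The form $a=D^JA(x_\iota)$ does not depend on $\iota$ and is determined by $(S,y)$. With $\delta^j=x_1^j-x_0^j$ we have $a[\,\cdot\,,\delta^J]=\sum_\iota\pm A(x_\iota)$. Draw $w_\iota$ independently from the law of $w$ given $(S,z_\iota)$, and put $\bar w=\sum\pm w_\iota$. Then
\[
E\rho(a[\,\cdot\,,\delta^J]-\bar w)\le Cp,\qquad I(\bar w;S\mid y,\mathbf U)\le2^{|J|}I(w;S\mid z)\le Cp .
\]
Draw $\delta^0$ from the Gibbs law of the matrix $a[\,\cdot\,,\delta^J]-\bar w$. The chain rule gives $I(\mathbf U,\bar w,\delta^0;S\mid y)\le Cp$. Given $y$, the reference law of $\delta^j$ for $j\in J$ is a translate of that of $U_1-U_0$. Lemma~\ref{replica}, with $\bar w[\delta^0]$ as its vector $w$, yields $R^\rho(a\mid y)\le Cp$. So there is $b$, drawn from $(a,y)$, with
\[
I(b;S\mid y)+E\rho(a-b)\le Cp .
\]

\emph{Step 2: removing the conditioning.} For $j\notin J$ let $a_j=D^{J\cup\{j\}}A(x_\iota)$. By Lemma~\ref{props}(i), draw a new point $\delta=(\delta^0,\dots,\delta^m)$ with
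\begin{equation}\label{witness}
\KL(\delta\mid S,y,b)+E|(a-b)[\delta]|^2+\sum_{j\notin J}E|a_j[\delta]|^2\le Cp .
\end{equation}
Let $\delta'=(\delta^j)_{j\in J_0}$ and $V=(\delta',a[\delta']+Z)$. By the chain rule,
\begin{equation}\label{one}
I(V;S\mid y)\le I(b;S\mid y)+\KL(\delta\mid S,y,b)+\tfrac12E|(a-b)[\delta]|^2\le Cp .
\end{equation}

Let $W_j=(S,\delta',(y^i)_{i\ne j})$ and $D_j=\KL(y^j\mid W_j\,\|\,\mu^j)$. The chain rule also gives $D_j\le\KL(y\mid S\,\|\,\mu)+\KL(\delta'\mid S,y)\le Cp$. Since $\mu$ is a product over blocks, tensorization of relative entropy gives
\[
\KL(y\mid S,V\,\|\,\mu)\le\sum_j\big(D_j+I(y^j;a[\delta']+Z\mid W_j)\big).
\]
For $j\in J$ the last information is zero. For $j\notin J$ put $X=x^j-\e^j$ and $B=a_j[\delta',\cdot\,]$. Then $B$ and $a[\delta']-BX$ are determined by $W_j$. By \eqref{rho} and \eqref{witness}, $E\rho(B)\le Cp$. Comparing with the Gaussian law of covariance $1+BB^\top$ gives
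\[
I(y^j;BX+Z\mid W_j)\le E\rho(B)+\tfrac12E\ip X{\Pi X},\qquad\Pi=B^\top B(1+B^\top B)^{-1}.
\]
Under $\mu^j$ the vector $X$ is $\sqrt2$-subgaussian, so
\[
\int e^{\ip X{\Pi X}/8}\,d\mu^j\le\det(1-\Pi/2)^{-1/2}\le e^{\rho(B)}.
\]
The entropy inequality now gives $E\ip X{\Pi X}\le8D_j+8E\rho(B)\le Cp$. Thus $\KL(y\mid S,V\,\|\,\mu)\le Cp$.

Together with \eqref{one}, Lemma~\ref{erasure} shows that $I(V;S,y)\le Cp$. By \eqref{mmse}, $w'=E[a[\delta']\mid V]$ satisfies $E|a[\delta']-w'|^2\le Cp$. Lemma~\ref{replica}, applied to $(\delta',w')$ with $W$ constant, gives $R^\rho(a)\le Cp$.
\end{proof}

For an $\R^n$-valued form or polynomial let $a^\flat=\operatorname{diag}(a)$, that is, $a^\flat[x^0,x]=(x_i^0\,a[x]_i)_{i\le n}$. This map is a Euclidean isometry. Its range consists of the tensors fixed by simultaneous sign changes of block $0$ and the output. Averaging over these sign changes projects onto the range, and it increases neither $\Phi$ nor $\|\cdot\|_*$. For a vector, $\|v^\flat\|_*=|v|_1$.

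\begin{proof}[Proof of Proposition~\ref{split}]
On the space of square integrable $\R^n$-valued functions of $\omega$ define two continuous seminorms:
\[
\phi_1(v)=\inf_{v=v_1+v_2}\big\{E|v_1|_1+\Phi(v_2\mid z)\big\},\qquad\phi_2(v)=\inf_{P(x)=v}\Phi_x(P\mid\tau).
\]
We claim that
\begin{equation}\label{claim}
E\ip yv\le C\big(\phi_1(v)+\phi_2(v)\big).
\end{equation}
Given this, the Hahn--Banach theorem yields $y=u+\eta$ with $E\ip uv\le C\phi_1(v)$ and $E\ip\eta v\le C\phi_2(v)$ for all $v$. The proposition then follows from Lemma~\ref{dual}.

To prove \eqref{claim}, let $v=P(x)$ with $\phi_1(v)+\Phi_x(P\mid\tau)\le1$. We treat the sets $J\subseteq[m]$ in order of decreasing size. At each step we subtract from $P$ a polynomial $P_J$ with $\Phi_x(P_J)\le C$, maintaining
\begin{equation}\label{inv}
\phi_1(P(x))+\Phi_x(P\mid\tau)\le C,\qquad E\|D^{J'}P(x)^\flat\|_*\le C\ \text{ for treated }J'.
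\end{equation}

Let $J$ be the next set. Apply Lemma~\ref{global} to $\lambda P^\flat$, divide by $\lambda$ and sum. The first term is controlled by Lemma~\ref{entropy}(ii), the second by Lemmas~\ref{entropy}(i) and~\ref{props}(ii), and the third by Lemma~\ref{props}(ii). Thus $\widehat{R^\rho}(D^JP(x)^\flat)\le C$. Lemma~\ref{decomp} and averaging over sign changes give
\[
D^JP(x)=h+\ell,\qquad\Phi(h)+E\|\ell^\flat\|_*\le C .
\]

Choose $b$ and $\lambda$ with $E[b\mid\omega]=h$ and $I(b;\omega)+\lambda^2E|b|^2\le C\lambda$. The point $x$ satisfies $S_3$. Apply Lemma~\ref{wick} to $\lambda b$ in the blocks $J$, divide the resulting polynomial by $\lambda$, and take its conditional expectation given $\omega$. This gives a polynomial $P_J$ in the blocks $J$, with $D^JP_J=h$ and $\Phi_x(P_J)\le C$. Both $\Phi_x(P_J\mid\tau)$ and $\Phi(P_J(x)\mid z)$ are at most $\Phi_x(P_J)$. Subtracting $P_J$ does not change the derivatives treated earlier. So \eqref{inv} persists, with $J$ treated.

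After the last set, $J=\emptyset$, we have
\[
v=\sum_JP_J(x)+\ell,\qquad\Phi_x(P_J)\le C,\qquad E|\ell|_1\le C .
\]
Now \eqref{claim} follows from Lemma~\ref{dual} and $|y|_\infty\le K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Let $a$ be an $\A$-valued random element. On functions of $(a,\bar\e)$ consider the seminorm
\[
\phi(w)=\inf\big\{E|v|_1+\Phi_{\bar\e}(P):\ w=v+P(\bar\e)\big\}.
\]
For $w=a[\bar\e,\cdot\,]$, the Hahn--Banach theorem gives $y$ with $E\ip yw=\phi(w)$ and $E\ip y{\cdot\,}\le\phi$. Then $|y|_\infty\le1$, and $(\bar\e,y)$ satisfies $S_{\sqrt2}$ by Lemma~\ref{dual}. By \eqref{cx}, $\phi(w)=Ea[\bar\e,y]\le C\beta(\A)$. Lemma~\ref{entropy}(ii) now gives $\Delta(\A)\le C\beta(\A)$.

Conversely, let $P$ be a function of $(a,\bar\e)$, and let $\lambda Q_\lambda$ nearly attain $R_{\bar\e}(\lambda P)$, with cost $p_\lambda$. Since $P$ is finitely valued, we may take $Q_\lambda=0$ for small $\lambda$ and $Q_\lambda=P$ for large $\lambda$, at an arbitrarily small extra cost. The conditional mean of $Q_{2\lambda}-Q_\lambda$ has seminorm $\Phi_{\bar\e}$ at most $C(p_\lambda+p_{2\lambda})/\lambda$. Summing gives $\Phi_{\bar\e}(P)\le C\widehat R_{\bar\e}(P)$.

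Now let $a$ attain the maximum in $\beta(\A)$. For any admissible $v$ and $P$, Lemma~\ref{dual} gives
\[
\beta(\A)=E\ip{\e^d}{v+P(\bar\e)}\le E|v|_1+C\widehat R_{\bar\e}(P).
\]
Hence $\beta(\A)\le C\Delta(\A)$.
\end{proof}

\end{document}
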